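\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{exmp}{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Fut}{\mathrm{Fut}}
\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}
\title{On the uniqueness of the limit of metrics in the continuity method on Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $X$ be any Fano manifold whose greatest Ricci lower bound $R(X)$ is less than $1$. For every reference form, we prove that the solutions of Aubin's continuity equation converge as $t\to R(X)$, without passing to a subsequence. The limit solves a singular complex Monge-Amp\`ere equation on a $\mathbb{Q}$-Fano variety. This variety depends only on $X$, and is its twisted K-polystable optimal degeneration. The limit metric depends on the reference form only through its restriction to a fixed proper subvariety. If $X$ is toric, then the limit variety is $X$, even for a reference form with no symmetry, and the limit metric has the cone angles predicted by Chi Li.
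\end{abstract}

\section{Introduction}
Let $X$ be a Fano manifold of dimension $n$, and write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. By a \emph{reference form} we mean a smooth closed semipositive $(1,1)$-form $\omega\in c_1(X)$, for example a K\"ahler metric. Aubin's continuity path is the family of equations
\begin{align}
Ric(\omega_t)=t\omega_t+(1-t)\omega. \tag*{$(*)_t$}\label{CM}
\end{align}
By Sz\'ekelyhidi \cite{Sz1}, it can be solved for $0\le t<R$, where
\[
R=R(X)=\sup\{t:\ Ric(\eta)>t\eta\ \text{ for some K\"ahler metric }\eta\in c_1(X)\}.
\]
We assume throughout that $R<1$, and study $\omega_t$ as $t\to R$. (If $R=1$, the twisting term disappears in the limit, which is then known to be unique by \cite{DaSz,LWX}.)

Suppose first that $X=X_\triangle$ is toric, with reflexive polytope $\triangle$ and barycenter $P_c$. The ray from $P_c$ through the origin meets $\partial\triangle$ at a point $Q$, and $Q=-\frac{R}{1-R}P_c$ by \cite{Li1}. Let $\cF$ be the smallest face containing $Q$. The vertices $p_\alpha$ of $\triangle$ give sections $s_\alpha$ of $-K_X$. Those with $p_\alpha\in\cF$ span a linear system $\mathfrak{L}_\cF$, and $\sum'$ denotes a sum over them. After the work of Shi-Zhu \cite{ShZh} on $Bl_p\PP^2$, Li proved the following.

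\begin{thm}[\cite{Li2}]\label{thmLi}
Let $X$ be toric and $\omega=dd^c\log\sum_\alpha|s_\alpha|^2$. There are a sequence $t_i\to R$ and $\sigma_i\in\Aut(X)$ such that $\sigma_i^*\omega_{t_i}$ converges to a K\"ahler current $\omega_\infty$ with bounded potential, smooth outside $Bs(\mathfrak{L}_\cF)$. For some constants $b_\alpha>0$,
\[
Ric(\omega_\infty)=R\omega_\infty+(1-R)\,dd^c\log\sum\nolimits' b_\alpha|s_\alpha|^2 .
\]
\end{thm}

Li expected a similar result for all toric reference metrics, and predicted cone singularities along the fixed divisor of $\mathfrak{L}_\cF$.

For general $X$, the closest result is due to Datar-Sz\'ekelyhidi \cite{DaSz}; see also Ross-Sz\'ekelyhidi \cite{RS}. Using the partial $C^0$-estimate of \cite{Sz2}, they showed that a subsequence of $(X,\omega_t)$ converges to a $\mathbb{Q}$-Fano variety $W$, with a K\"ahler-Einstein metric twisted by some positive current $\beta$. Their argument allows $W$ and $\beta$ to depend on the subsequence and on $\omega$. They also note \cite[\S3.1]{DaSz} that it does not exhibit the pair $(W,\beta)$ as the central fiber of a degeneration of $(X,\omega)$, because the space of currents is infinite dimensional. On the algebraic side, Blum-Liu-Zhou \cite{BLZ} constructed a unique twisted K-polystable optimal degeneration of $X$, and expected it to be related to these limits. We settle these questions for all $X$ and all $\omega$.

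To state the result, embed $X\subset\PP^N$ by a basis of $H^0(X,-mK_X)$, and put $\theta=\frac1m dd^c\log|z|^2$. Given integers $0=\xi_0=\dots=\xi_k<\xi_{k+1}\le\dots\le\xi_N$, with $k<N$, let
\[
W=\lim_{\zeta\to0}\mathrm{diag}(\zeta^{-\xi_j})\cdot X,\qquad \Pi(z)=(z_0,\dots,z_k,0,\dots,0).
\]
Limits of varieties are taken in the Hilbert scheme. Put
\[
B=W\cap\PP(\ker\Pi),\qquad Z=X\cap\PP(\mathrm{im}\,\Pi),\qquad W^\circ=W_{reg}\setminus B,
\]
and $\pi([z])=[\Pi z]$. The coordinates $z_0,\dots,z_k$ play the role of $\mathfrak{L}_\cF$.

\begin{thm}\label{main}
Let $X$ be a Fano manifold with $R<1$. One can choose $m$, the basis and the $\xi_j$, depending only on $X$, so that $W$ is a $\mathbb{Q}$-Fano variety, $\cO_W(1)\cong-mK_W$, $\pi$ maps $W\setminus B$ onto $Z\subsetneq X$, and the following holds for every reference form $\omega=\theta|_X+dd^cf$.
\begin{enumerate}
\item There are $g_t\in PGL(N+1)$ such that, as $t\to R$, we have $g_tX\to W$, $[g_t^{-1}]\to[\Pi]$, and
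\[
(g_t)_*\omega_t\longrightarrow\omega_\infty=\theta+dd^c\psi_\infty,\qquad \psi_\infty\in C^0(W)\cap C^\infty(W^\circ).
\]
The potentials converge uniformly, and smoothly on compact subsets of $W^\circ$. No subsequence is taken.
\item $\omega_\infty$ is a K\"ahler current, and
\begin{equation}\label{mainMA}
(\theta+dd^c\psi_\infty)^n=e^{-R\psi_\infty-(1-R)f\circ\pi}\Big(\sum_{j\le k}\frac{|z_j|^2}{|z|^2}\Big)^{-\frac{1-R}{m}}\Omega ,
\end{equation}
where $\Omega$ is a volume form on $W_{reg}$ with $Ric(\Omega)=\theta$.
\item $(X,\omega_t)$ converges in the Gromov-Hausdorff sense to the metric completion of $(W^\circ,\omega_\infty)$, which is homeomorphic to $W$.
\item Up to automorphisms $\sigma$ of $W$ with $[\Pi\sigma]=[\Pi]$, the current $\omega_\infty$ is determined by $\omega|_Z$.
\end{enumerate}
Moreover, $W$ is the twisted K-polystable optimal degeneration of $X$ of \cite{BLZ}.
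\end{thm}

In the toric case the polytope determines all these data. Let $X_\cF\subset X$ be the toric subvariety of $\cF$, and $\pi:X\setminus Bs(\mathfrak{L}_\cF)\to X_\cF$ the toric retraction. Let $D_i$ be the toric divisors, with primitive inward normals $v_i$ and defining sections $s_{D_i}$. The fixed divisor of $\mathfrak{L}_\cF$ is $\sum a_iD_i$, where $a_i=1+\min_{\cF}\langle\cdot,v_i\rangle$. Using smooth Hermitian metrics, write
\[
\sum\nolimits'\|s_\alpha\|^2=\varrho\,\prod_i\|s_{D_i}\|^{2a_i}.
\]
The function $\varrho$ is smooth, and its zero set has complex codimension at least two.

\begin{thm}\label{toric}
Let $X$ be a toric Fano manifold with $R<1$, and let $\omega$ be any reference form, not necessarily invariant. Then Theorem \ref{main} holds with $W=X$, $Z=X_\cF$ and $B=Bs(\mathfrak{L}_\cF)$. There are $\sigma_t\in\Aut(X)$ such that $\sigma_t^*\omega_t\to\omega_\infty$ as $t\to R$, and
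\begin{equation}\label{toricRic}
Ric(\omega_\infty)=R\omega_\infty+(1-R)\Big(\pi^*\omega+\sum a_i[D_i]\Big),
\end{equation}
where $\pi^*\omega$ is extended by zero across $B$. Let $\omega_{cone}$ be a model conic metric with angle $2\pi(1-(1-R)a_i)$ along each $D_i$. Then on $X\setminus B$,
\begin{equation}\label{conic}
C^{-1}\omega_{cone}\le\omega_\infty\le C\varrho^{-(1-R)}\omega_{cone}.
\end{equation}
\end{thm}

For the form in Theorem \ref{thmLi}, the bracket in \eqref{toricRic} is $dd^c\log\sum'|s_\alpha|^2$, so that theorem is a special case. That form can degenerate along the toric boundary, which is one reason to allow semipositive $\omega$. Estimate \eqref{conic} gives the predicted conic behavior wherever $\varrho>0$. We do not find a local model at the zeros of $\varrho$.

The main observation is that $g_*\omega$ is the pull-back of the fixed form $\omega$ by the linear map $g^{-1}$. Every limit of such forms is therefore the pull-back of $\omega$ by a possibly singular matrix. So the pairs $(W,\beta)$ are parametrized by a projective variety, the same one for all $\omega$. On this variety we use the slice and connectedness argument of Donaldson-Sun \cite{DS2} (see also \cite{Do,CSW}), together with a twisted form of Berman's proof of K-polystability \cite{Be}. Our pairs are quasimaps to $X$; the K-stability of quasimaps from curves is studied in \cite{HH}. The proof of \eqref{conic} follows Datar-Song \cite{DaSo}.

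\section{Consequence of the partial $C^0$-estimate}\label{sec2}
We first recall the standard facts about \ref{CM} for $0<t<R$. A change of reference form changes the twisted energy functionals by a bounded amount, and a solution exists for every reference form \cite{Sz1,BBJ}. Since $\int_X\omega^n>0$, the form $\omega$ is positive on an open set. So no nonzero holomorphic vector field $w$ satisfies $\iota_w\omega=0$. Hence the solution is unique \cite{Bern}, and the linearized operator is invertible by Bochner's formula. In particular $\omega_t$ depends continuously on $(t,\omega)$.

Let $\mathcal K$ be the set of K\"ahler metrics $\eta\in c_1(X)$ with $Ric(\eta)\ge\frac R2\eta$. They have bounded diameter and fixed volume $V=c_1(X)^n$. A Hermitian metric on $-K_X$ with curvature $\eta$, together with the measure $\eta^n$, gives an inner product on $H^0(X,-mK_X)$. We call the map defined by an orthonormal basis $\{s_j\}$ an \emph{$\eta$-orthonormal embedding}. We use the following theorem of Liu-Sz\'ekelyhidi, which extends \cite{DS1,Sz2}.

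\begin{prop}[\cite{LS}]\label{partial}
There are $m$ and $C$, depending only on $X$, such that $-mK_X$ is very ample and the following holds.
\begin{enumerate}
\item For $\eta\in\mathcal K$ and an $\eta$-orthonormal embedding $T$, the function $\psi=-\frac1m\log\sum|s_j|^2$ satisfies
\[
\eta=T^*\theta+dd^c\psi,\qquad |\psi|+|\nabla\psi|_\eta\le C,\qquad T^*\theta\le C\eta .
\]
\item Any sequence $(\eta_i,T_i)$ has a subsequence along which $(X,\eta_i)$ has a Gromov-Hausdorff limit, the maps $T_i$ converge to a homeomorphism from this limit onto a normal variety $W\subset\PP^N$, and $T_i(X)\to W$ as cycles.
\end{enumerate}
\end{prop}

In (2) we also have $T_i(X)\to W$ in the Hilbert scheme. Indeed, any flat limit is the special fiber of a family of copies of $X$ over a smooth curve. It is generically reduced with normal reduction, so it is reduced by Hironaka's lemma \cite[III.9.11--12]{Ha}.

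If $W_i\to W$ in the Hilbert scheme, then near each smooth point of $W$ the $W_i$ are graphs which converge smoothly to $W$. This gives the meaning of smooth convergence of tensors on $W_i$. Functions $\psi_i$ on $W_i$ converge \emph{uniformly} to $\psi$ if $\psi_i(x_i)\to\psi(x)$ whenever $x_i\to x$.

From now on we fix this $m$, and an embedding $X\subset\PP^N$ by $|-mK_X|$.

\section{Discussion of the limit pairs}
\subsection{A projective variety of pairs}\label{pairs}
Call $W\subset\PP^M$ \emph{admissible of level $m$} if it is a $\mathbb{Q}$-Fano variety (so normal and klt) embedded by the complete linear system $|-mK_W|$. Then $W$ spans $\PP^M$, and $\Aut(W)\subset PGL(M+1)$. There is a nowhere vanishing section $\nu$ of $mK_W\otimes\cO(1)$, unique up to a scalar. With the Fubini-Study metric on $\cO(1)$, it defines a volume form $\Omega=|\nu|^{2/m}$ on $W_{reg}$, and $Ric(\Omega)=\theta$. For a nonzero matrix $A$, put
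\[
u_A=\frac1m\log\frac{|Az|^2}{|z|^2}.
\]
For invertible $g$ we have
\begin{equation}\label{cocycle}
g^*\theta=\theta+dd^cu_g,\qquad g^*u_{Ag^{-1}}=u_A-u_g,\qquad g^*|g_*\nu|^{2/m}=e^{-u_g}|\nu|^{2/m}.
\end{equation}

Let $G=PGL(N+1)$ and $\PU=PU(N+1)$. The group $G$ acts on $\mathrm{Hilb}(\PP^N)\times\PP(\mathrm{End}\,\C^{N+1})$ by $g\cdot(W,[A])=(gW,[Ag^{-1}])$. Define
\[
o=(X,[I]),\qquad Y=\overline{G\cdot o}.
\]
The stabilizer of $p$ is written $G_p$. Note that $G_o$ is trivial, and that $Y$ does not involve any reference form.

Let $p=(W,[A])\in Y$, with $W$ normal and spanning $\PP^N$. Write $\hat W,\hat X$ for the affine cones. Then $A\hat W\subset\hat X$, because this closed condition holds on $G\cdot o$. So $A$ defines a morphism
\[
\pi:W\setminus B\to X,\qquad B=W\cap\PP(\ker A)\ne W.
\]
As before, put $W^\circ=W_{reg}\setminus B$. For a reference form $\omega=\theta|_X+dd^cf$, define
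\[
\chi=u_A+f\circ\pi,\qquad \beta=\theta+dd^c\chi .
\]
Outside $B$ we have $\beta=\pi^*\omega\ge0$, and $\chi$ tends to $-\infty$ at $B$. Thus $\chi$ is $\theta$-psh on $W$, and $\chi-u_A$ is bounded. If $p=g\cdot o$, then $\beta=g_*\omega$.

We call $p$ an \emph{Einstein point for $\omega$} if $W$ is admissible and there is a continuous $\theta$-psh function $\psi$ such that $\theta_\psi=\theta+dd^c\psi$ satisfies
\begin{align}
\theta_\psi^n=c\,e^{-R\psi-(1-R)\chi}\,\Omega \tag*{$(**)$}\label{TKE}
\end{align}
for some $c>0$. The pair $(p,\psi)$ is \emph{normalized} if $z_0,\dots,z_N$ are orthonormal for
\begin{equation}\label{L2}
\langle\ell,\ell'\rangle_\psi=\int_W\frac{\ell(z)\overline{\ell'(z)}}{|z|^2}\,e^{-m\psi}\,\theta_\psi^n .
\end{equation}
By \eqref{cocycle}, if $\psi$ solves \ref{TKE} at $g\cdot p$, then $g^*\psi+u_g$ solves it at $p$. Moreover $\ell\mapsto\ell\circ g$ is an isometry between the two inner products \eqref{L2}. In particular the set of Einstein points is $G$-invariant.

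\subsection{Equation for a subsequential limit}
For a fixed K\"ahler form, a limit equation was obtained in \cite{DaSz}. We need to let the form vary and to identify the twisting current.

\begin{prop}\label{limit}
Let $t_i\to R$, with $R/2\le t_i<R$. Let $\omega^i=\theta+dd^cf_i$ be reference forms with $f_i\to f$ smoothly, and put $\omega=\theta+dd^cf$. Let $\eta_i$ solve $(*)_{t_i}$ for $\omega^i$, and let $g_i|_X$ be an $\eta_i$-orthonormal embedding, where $g_i\in GL(N+1)$.

After passing to a subsequence, $g_i\cdot o$ converges to an Einstein point $p=(W,[A])$ for $\omega$. The potentials $\psi_i$ of Proposition \ref{partial} converge uniformly, and smoothly on $W^\circ$, to a solution $\psi$ of \ref{TKE}. The pair $(p,\psi)$ is normalized, and $\theta_\psi\ge C^{-1}\theta$.
\end{prop}

\begin{proof}
Regard $\eta_i$ and $\psi_i$ as living on $W_i=g_iX$. By Proposition \ref{partial} and Arzel\`a-Ascoli, we may assume that $W_i\to W$ with $W$ normal, and that $\psi_i\to\psi\in C^0(W)$ uniformly. We may also assume $A_i=g_i^{-1}/\|g_i^{-1}\|\to A$. For a linear form $\ell$ of unit length, orthonormality gives $1\le C\sup_{W_i}|\ell|^2/|z|^2$. So $W$ spans $\PP^N$.

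Let $\chi_i=u_{A_i}+f_i\circ g_i^{-1}$. Then $\chi_i\le C$, and $\chi_i\to\chi$ smoothly on $W^\circ$. For a suitable trivializing section $\nu_i$ of $mK_{W_i}\otimes\cO(1)$, equation $(*)_{t_i}$ reads
\begin{equation}\label{MAi}
\eta_i^n=e^{-t_i\psi_i-(1-t_i)\chi_i}\,|\nu_i|^{2/m}.
\end{equation}
Hence $\int_{W_i}|\nu_i|^{2/m}\le C$. By the sub-mean value inequality, the $\nu_i$ are uniformly bounded near each point of $W_{reg}$. A subsequence converges to a holomorphic section $\nu$ on $W_{reg}$, with $\int|\nu|^{2/m}<\infty$. From \eqref{MAi} and $\eta_i\ge C^{-1}\theta$, we see that $\nu$ does not vanish on $W^\circ$. By Hurwitz's theorem it has no zero on $W_{reg}$.

Therefore $-mK_W\cong\cO_W(1)$. The finiteness of $\int|\nu|^{2/m}$ means that $W$ is klt \cite{EGZ}. Flatness and Kawamata-Viehweg vanishing give $h^0(W,\cO(1))=N+1$. So $W$ is admissible.

On compact subsets of $W^\circ$, \eqref{MAi} bounds $\eta_i^n/\theta^n$ from above. Thus $C^{-1}\theta\le\eta_i\le C\theta$ there, and the Evans-Krylov and Schauder estimates give $\psi_i\to\psi$ smoothly. So $\psi$ is $\theta$-psh and solves \ref{TKE} on $W^\circ$. Being continuous, it is $\theta$-psh on $W$. The Monge-Amp\`ere measure of a bounded potential does not charge proper analytic sets. So \ref{TKE} holds on $W$, and $\int_{W^\circ}\theta_\psi^n=V$. No mass is lost in the limit, and therefore orthonormality is preserved.
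\end{proof}

\subsection{The Gromov-Hausdorff limit}
\begin{lem}\label{GH}
Along the subsequence in Proposition \ref{limit}, the Gromov-Hausdorff limit of $(X,\eta_i)$ is the metric completion of $(W^\circ,\theta_\psi)$.
\end{lem}

\begin{proof}
We use a standard cutoff argument. Let $d$ be the limit distance on $W$, and $d^\circ$ the length distance of $(W^\circ,\theta_\psi)$. The set $W^\circ$ is dense, and $d\le d^\circ$ on it by smooth convergence. It remains to prove $d^\circ\le d$. We may assume that $\Sigma=W\setminus W^\circ$ is nonempty.

From homogeneous equations of $\Sigma$ we get a $\theta$-psh function $\varphi\le-1$ on $\PP^N$, smooth outside $\Sigma$ and tending to $-\infty$ at $\Sigma$. We have
\[
\theta+dd^c(-\log(-\varphi))\ge\varphi^{-2}d\varphi\wedge d^c\varphi,
\]
so $\int_{W_i}\varphi^{-2}d\varphi\wedge d^c\varphi\wedge\eta_i^{n-1}\le V$. Let $\kappa_\epsilon=\kappa(\epsilon\log(-\varphi))$, where $\kappa$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By Cauchy-Schwarz, $\int_{W_i}|\nabla\kappa_\epsilon|\,\eta_i^n\le C\epsilon$.

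Fix $x,y\in W^\circ$, and relatively compact $d^\circ$-balls around them of small radius $\delta$. Transplant these balls to $W_i$. For small $\epsilon$ and large $i$, we have $\kappa_\epsilon=1$ on them. By the segment inequality \cite[Theorem 2.11]{CC}, they are joined by a minimal $\eta_i$-geodesic along which $\int|\nabla\kappa_\epsilon|\le C_\delta\,\epsilon$. Fix $\epsilon$ with $C_\delta\epsilon<1$. Then this geodesic stays in the support of $\kappa_\epsilon$, where the metrics converge smoothly. Letting $i\to\infty$ gives $d^\circ(x,y)\le d(x,y)+4\delta$. Now let $\delta\to0$.
\end{proof}

\section{Proof of Theorem \ref{main}}
We show that Einstein points have reductive stabilizers, and that an Einstein point cannot degenerate to one in a different orbit. A slice argument then shows that the orbit is locally constant on the set of limit points.

\subsection{Ding functional and reductivity}
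For admissible $W$ and $\theta$-psh $\chi$, define on bounded $\theta$-psh functions
\begin{align*}
E(\psi)&=\frac1{(n+1)V}\sum_{j=0}^n\int_W\psi\,\theta_\psi^j\wedge\theta^{n-j},\\
\cD_\chi(\psi)&=-E(\psi)-\frac1R\log\int_We^{-R\psi-(1-R)\chi}\,\Omega .
\end{align*}
Up to an additive constant, $\cD_\chi(\psi)$ depends only on the currents $\theta_\psi$ and $\theta+dd^c\chi$, and not on the embedding. When finite, it is Lipschitz in $\psi$ for the sup norm. Also
\begin{equation}\label{mono}
\chi\le\chi'+C\quad\Longrightarrow\quad\cD_\chi\le\cD_{\chi'}+C'.
\end{equation}
We need the following known results, which rest on Berndtsson's convexity theorem \cite{Bern}.

\begin{prop}[\cite{BBEGZ}; {\cite[Proposition 5 and \S6]{DaSz}}]\label{ding}
Let $(W,[A])$ be an Einstein point for $\omega$.
\begin{enumerate}
\item $\cD_\chi$ is convex along bounded weak geodesics.
\item A bounded $\theta$-psh function minimizes $\cD_\chi$ if and only if it solves \ref{TKE}.
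\item If $\psi,\psi'$ are continuous solutions, there is a holomorphic vector field $w$ on $W$ with $\iota_w\beta=0$, such that $\mathrm{Im}\,w$ preserves $\theta_\psi$, and the time one flow $\sigma$ of $\mathrm{Re}\,w$ satisfies $\sigma^*\theta_\psi=\theta_{\psi'}$.
\end{enumerate}
\end{prop}

Here every bounded solution is continuous. Indeed, $e^{-(1-R)\chi}\Omega$ has finite mass and, up to a bounded factor, analytic singularities. So on a resolution its density is in $L^{1+\epsilon}$, and \cite{EGZ,CGZ} apply.

\begin{lem}\label{unique}
Let $p=(W,[A])$ be an Einstein point for $\omega$.
\begin{enumerate}
\item The automorphism $\sigma$ in Proposition \ref{ding}(3) lies in $G_p$.
\item If $(p,\psi)$ and $(g\cdot p,\psi')$ are normalized solutions for $\omega$, then $g\cdot p\in\PU\cdot p$. If $g=1$, then $\psi=\psi'$.
\item If $(p,\psi)$ is normalized, then $G_p$ is reductive, with maximal compact subgroup $G_p\cap\PU$.
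\end{enumerate}
\end{lem}

\begin{proof}
(1) We claim that $d\pi(w)=0$. Let $Z'$ be the closure of $\pi(W^\circ)$. If it is a point, there is nothing to prove. Otherwise $\int_{Z'}\omega^{\dim Z'}>0$ by ampleness, so $\omega|_{Z'}$ is positive definite on a nonempty open subset of $Z'_{reg}$. Over this set, $\iota_w\pi^*\omega=0$ forces $d\pi(w)=0$. The claim follows by analytic continuation.

Hence $\pi\circ\sigma=\pi$. That is, $A\sigma z=h(z)Az$ on $\hat W$ for a nonzero rational function $h$ on $W$. This gives $\sigma^*\beta=\beta+\frac1mdd^c\log|h|^2$. But $\sigma^*\beta=\beta$ on $W_{reg}$ by Cartan's formula. So $h$ has no zeros or poles, and is constant. Since $W$ spans $\PP^N$, we get $[A\sigma]=[A]$.

(2) By (1), $g^*\theta_{\psi'}=\sigma^*\theta_\psi$ with $\sigma\in G_p$. The flow of $\mathrm{Im}\,w$ preserves $\theta_\psi$, so it preserves \eqref{L2} up to scale and lies in $\PU$. Thus $\sigma$ is represented by a positive Hermitian matrix. The element $\gamma=g\sigma^{-1}$ satisfies $\gamma^*\theta_{\psi'}=\theta_\psi$. Both solutions are normalized, so $\gamma\in\PU$, and $g\cdot p=\gamma\cdot p$. Note that $g=\gamma\sigma$ is the polar decomposition of $g$. If $g=1$, then $\gamma=1$ and $\theta_{\psi'}=\theta_\psi$. The normalization fixes the additive constant.

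(3) Apply the proof of (2) to $g\in G_p$ and $\psi'=\psi$. Both polar factors of $g$ lie in $G_p$. So the algebraic group $G_p$ is stable under taking adjoints, which implies (3).
\end{proof}

\subsection{Degenerations of Einstein points}
In this subsection $W\subset\PP^M$ is admissible of an arbitrary level, which we still call $m$. Let $\xi$ be a Hermitian matrix with integer eigenvalues. Put $\lambda(\zeta)=\zeta^{-\xi}$, and assume that $W_0=\lim_{\zeta\to0}\lambda(\zeta)W$ is admissible of the same level. This defines a special test configuration $\mathcal W$. Write
\[
\lambda_r=\lambda(e^{-r/2})=e^{r\xi/2},\qquad u_r=u_{\lambda_r}|_W .
\]
Let $\nu_0$ trivialize $mK_{W_0}\otimes\cO(1)$. For a nonzero matrix $A$, define $A_0\ne0$ and numbers $a,b,e_0$ by
\[
A\lambda(\zeta)^{-1}=\zeta^a(A_0+O(\zeta)),\quad \lambda(\zeta)_*\nu_0=\zeta^b\nu_0,\quad e_0=\frac1V\int_{W_0}\frac{\langle\xi z,z\rangle}{m|z|^2}\,\theta^n .
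\]
Set
\begin{equation}\label{mu}
\mu=\Big(\frac bm-e_0\Big)+(1-R)\Big(e_0-\frac am\Big).
\end{equation}
Since $A_0\lambda(\zeta)^{-1}=\zeta^aA_0$, the number $\mu$ depends only on $(W_0,[A_0])$ and $\xi$.

\begin{lem}\label{slope}
As $r\to+\infty$, we have $R\,\cD_{u_A}(u_r)\le\mu r+o(r)$. If $(W_0,[A_0])$ is an Einstein point for some reference form, then $\mu=0$.
\end{lem}

\begin{proof}
We have
\[
\frac{d}{dr}E(u_r)=\frac1V\int_{\lambda_rW}\frac{\langle\xi z,z\rangle}{m|z|^2}\,\theta^n\longrightarrow e_0,
\]
so $E(u_r)=e_0r+o(r)$.

On the locus where $\mathcal W\to\C$ is smooth, the $\lambda(\zeta)_*\nu$ form a rational section of $mK_{\mathcal W/\C}\otimes\cO(1)$. Its divisor is a multiple $b'W_0$ of the reduced irreducible central fiber. So $\zeta^{-b'}\lambda(\zeta)_*\nu$ converges on $(W_0)_{reg}$ to a nonzero constant multiple of $\nu_0$. Equivariance gives $b'=b$.

Put $\nu_r=e^{rb/2}(\lambda_r)_*\nu$ and $A_r=e^{ra/2}A\lambda_r^{-1}$ for $r>0$. By \eqref{cocycle},
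\[
\int_We^{-Ru_r-(1-R)u_A}|\nu|^{2/m}=e^{-r(b-(1-R)a)/m}\int_{\lambda_rW}e^{-(1-R)u_{A_r}}|\nu_r|^{2/m}.
\]
The functions $u_{A_r}$ are uniformly bounded above, and $\nu_r$ has a nonzero limit. So the last integral is bounded below by a positive constant. This proves the inequality.

Now do the same computation with $(W_0,A_0)$ in place of $(W,A)$. Every step is then an equality, for all real $r$. So on $W_0$,
\[
R\,\cD_{u_{A_0}}(u_{\lambda_r})=R\,\cD_{u_{A_0}}(0)+\mu r,\qquad r\in\mathbb R.
\]
At an Einstein point, $\cD_{u_{A_0}}$ is bounded below by Proposition \ref{ding}(2) and \eqref{mono}. Hence $\mu=0$.
\end{proof}

The next lemma adapts Berman's argument \cite{Be}.

\begin{lem}\label{rigid}
Let $q=(W,[A])$ be an Einstein point for some reference form, with Ding functional $\cD_\chi$. Embed $W$ admissibly at any level, and let $\lambda$ be as above. Suppose that $\cD_\chi(u_r)\le o(r)$. Then for large $r$ we have $\lambda_r=h_r\sigma_r$, where $\sigma_r\in G_q\subset\Aut(W)$ and $h_r$ stays in a compact subset of $PGL(M+1)$.
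\end{lem}

\begin{proof}
Let $\psi$ be a continuous solution of \ref{TKE}. By \cite[Proposition 2.7]{Be}, the normal test configuration $\mathcal W$ gives a weak geodesic ray $\psi_r$ starting from $\psi$, which defines a locally bounded metric on $\cO_{\mathcal W}(1)$ over the unit disc. This means that $|\psi_r-u_r|\le C$ for all $r\ge0$.

The function $r\mapsto\cD_\chi(\psi_r)$ is convex, is minimal at $r=0$, and is at most $o(r)$. So it is constant, and every $\psi_r$ solves \ref{TKE}. By Lemma \ref{unique}(1), $\theta_{\psi_r}=\sigma_r^*\theta_\psi$ with $\sigma_r\in G_q$. Choose the matrix representing $\sigma_r$ so that $\psi_r=\sigma_r^*\psi+u_{\sigma_r}$. Then $|u_{\sigma_r}-u_r|\le C$ on $W$. Hence $h_r=\lambda_r\sigma_r^{-1}$ satisfies
\[
C^{-1}|z|\le|h_rz|\le C|z|,\qquad z\in\hat W .
\]
Since $\hat W$ contains a basis of $\C^{M+1}$, the matrices $h_r$ are bounded. The cone $\hat W_0$ also contains a basis, which is a limit of bases in $\lambda_r\hat W=h_r\hat W$. The matrices $h_r^{-1}$ are bounded on these bases, so they are bounded too.
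\end{proof}

\subsection{A slice argument}
The following argument is that of \cite{Do,DS2}, in our setting.

\begin{lem}\label{slice}
Let $p\in Y$ have reductive stabilizer $S=G_p$. There is a $G$-invariant open neighborhood $\mathcal U$ of $p$ in $Y$ with the following property. For each $q\in\mathcal U$ there are $g\in G$ and a one parameter subgroup $\lambda$ of $S$, possibly trivial, such that $\lim_{\zeta\to0}\lambda(\zeta)g\cdot q=p$.
\end{lem}

\begin{proof}
Embed $Y$ equivariantly in $\PP(\mathbb V)$ for a representation $\mathbb V$ of $G$, and write $p=[v]$. Let $\mathbb V'$ be an $S$-invariant complement to $\C v+\mathfrak g v$. The affine space $L=\{[v+x]:x\in\mathbb V'\}$ is a linear representation of $S$ with origin $p$. Its codimension is $\dim G-\dim S$.

Let $L^\circ$ be the set of $y\in L$ with $T_yL+\mathfrak g\cdot y=T_y\PP(\mathbb V)$. It is Zariski open in $L$, is $S$-invariant, and contains $p$. The map $G\times L^\circ\to\PP(\mathbb V)$ is a submersion, hence open. It follows that $O=(G\cdot o)\cap L^\circ$ is dense in $Y\cap L^\circ$.

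By transversality, $O$ is a smooth variety of pure dimension $\dim S$. The group $S$ acts freely on it. So $O$ is a finite union of $S$-orbits $O_1,\dots,O_l$. Remove from $L^\circ$ those closures $\overline{O_j}$ which do not contain $p$. Call the result $L'$, and put $\mathcal U=Y\cap(G\cdot L')$.

If $q\in\mathcal U$, some translate $g\cdot q\in L$ lies in a closure $\overline{O_j}$ which contains $p$. So every $S$-invariant polynomial on $L$ has the same value at $g\cdot q$ as at the origin. The Hilbert-Mumford criterion now gives $\lambda$.
\end{proof}

Suppose that $(p,\psi)$ is normalized. By Lemma \ref{unique}(3), we can conjugate $\lambda$ in $S$, changing $g$ accordingly, so that $\lambda(S^1)\subset\PU$. Then $\lambda(\zeta)=\zeta^{-\xi}$ for a Hermitian $\xi$ with integer eigenvalues.

\begin{prop}\label{isolated}
Let $(p,\psi)$ be a normalized solution for some reference form. If $q\in\mathcal U$ is an Einstein point, for a possibly different reference form, then $q\in G\cdot p$.
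\end{prop}

\begin{proof}
After translating $q=(W,[A])$, we have $\lambda(\zeta)\cdot q\to p$. Since $p$ is an Einstein point, Lemma \ref{slope} gives $\mu=0$ and $\cD_{u_A}(u_r)\le o(r)$. By \eqref{mono}, the Ding functional of $q$ satisfies the same bound. Lemma \ref{rigid} gives $p=\lim\lambda_r\cdot q=\lim h_r\cdot q$, with $h_r$ in a compact subset of $G$. So $p\in G\cdot q$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{main}}
\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: all limits lie in one orbit.}
Take two reference forms $\omega^0,\omega^1$, and put $\omega^s=(1-s)\omega^0+s\omega^1$. Let $g_{t,s}$ give an orthonormal embedding for the solution of \ref{CM} with reference form $\omega^s$. By Section \ref{sec2}, the map
\[
\Phi:[R/2,R)\times[0,1]\to Y/\PU,\qquad \Phi(t,s)=[g_{t,s}\cdot o]
\]
is well defined and continuous. The target is a compact metrizable space. So
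\[
\mathcal C=\bigcap_{0<\epsilon<R/2}\overline{\Phi([R-\epsilon,R)\times[0,1])}
\]
is nonempty, compact and connected. By Proposition \ref{limit}, each point of $\mathcal C$ carries a normalized solution for some $\omega^s$. By Proposition \ref{isolated}, the $G$-orbits partition $\mathcal C$ into relatively open sets. So $\mathcal C$ comes from a single orbit $\mathbf O\subset Y$. As $\omega^0$ and $\omega^1$ were arbitrary, $\mathbf O$ contains the limit points for all reference forms.

We have $o\notin\mathbf O$. Otherwise $W^\circ=W\cong X$ in Proposition \ref{limit}, and for a K\"ahler form $\omega$ we would get a smooth solution of $(*)_R$. Since $R<1$, this solution would satisfy $Ric(\omega_R)>t\omega_R$ for some $t>R$, which is impossible.

\emph{Step 2: description of the orbit.}
Fix a point $p\in\mathbf O$ carrying a normalized solution. Its neighborhood $\mathcal U$ is $G$-invariant, so it contains $o$. Thus $\zeta^{-\xi}g\cdot o\to p$ for some $g$ and $\xi$. Moving $p$ by $\PU$ and adding a scalar to $\xi$, we may assume that $\xi$ is diagonal, with entries $0=\xi_0\le\dots\le\xi_N$.

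Replace the initial embedding $X$ by $gX$. This replaces each pair $(W,[A])$ by $(W,[gA])$, and changes neither $\beta$ nor \ref{TKE}. So we may assume $g=1$. Then
\[
p=\lim_{\zeta\to0}(\zeta^{-\xi}X,[\zeta^{\xi}])=(W,[\Pi]),
\]
and $k<N$ because $p\ne o$. Since $X$ spans $\PP^N$, we have $Z\ne X$. The inclusion $\Pi\hat W\subset\hat X$ gives $\pi(W\setminus B)\subset Z$. The points of $Z$ are fixed by $\zeta^{-\xi}$, so they lie in $W$. They are also fixed by $\pi$, so $\pi$ is onto $Z$. In particular $Z$ is irreducible.

\emph{Step 3: convergence.}
Fix any $\omega$. By Step 1 and Lemma \ref{unique}(2), the path $[g_t\cdot o]$ has exactly one limit point in $Y/\PU$. So the orthonormal bases can be chosen such that $g_t\cdot o\to h\cdot p$, for some $h\in G$. By the same lemma, $h\cdot p$ carries only one normalized solution for $\omega$. Every sequence $t_i\to R$ has a subsequence to which Proposition \ref{limit} and Lemma \ref{GH} apply, and the limit is always this solution. Hence the whole family converges. Replacing $g_t$ by $h^{-1}g_t$ gives (1), (2) and (3), because \ref{TKE} at $p$ is \eqref{mainMA}. This step works equally for any other point $p$ of $\mathbf O$.

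If two reference forms agree on $Z_{reg}$, the difference of their potentials is pluriharmonic on a resolution of $Z$. So it is constant on $Z$, and the two equations \eqref{mainMA} agree up to a constant factor. Now (4) follows from Lemma \ref{unique}(1).

\emph{Step 4: identification of $W$.}
We have $R=\delta(X)$, the stability threshold \cite{BBJ,CRZ}. We recall \cite[Theorems 1.1 and 1.2]{BLZ}. On a $\mathbb{Q}$-Fano variety with $\delta=R$, every normal test configuration satisfies
\[
\Fut_{1-R}:=\Fut+(1-R)\|\cdot\|_{\mathrm{m}}\ge0,
\]
where $\|\cdot\|_{\mathrm m}$ is the minimum norm. The nontrivial ones with equality are called optimal. They are special, and their central fibers again have $\delta=R$. The variety is twisted K-polystable if all its optimal test configurations are products. Up to isomorphism, exactly one central fiber of an optimal test configuration of $X$ is twisted K-polystable.

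If $A=I$, then $a$ is the least eigenvalue of $\xi$. In this case the two brackets in \eqref{mu} are the standard expressions for the Futaki invariant and the minimum norm of a special test configuration. (When $a=0$, the numbers $b/m$ and $e_0$ are the log discrepancy and the expected vanishing order of the associated valuation; see \cite{BHJ} and \cite[\S2]{BLZ}.) Thus $\mu=\Fut_{1-R}$ when $A=I$.

The test configuration of Step 2 has $\mu=0$ by Lemma \ref{slope}. Its minimum norm $e_0$ is positive, since $W$ spans $\PP^N$ and $k<N$. So it is optimal, and $\delta(W)=R$.

Now let $\mathcal W$ be an optimal test configuration of $W$. It is special, so it is induced by some $\lambda$ in an admissible embedding of sufficiently divisible level. In that embedding $\chi\le C=u_I+C$. By \eqref{mono} and Lemma \ref{slope} with $A=I$,
\[
R\,\cD_\chi(u_r)\le\Fut_{1-R}(\mathcal W)\,r+o(r)=o(r).
\]
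By Lemma \ref{rigid}, the central fiber $\lim h_rW$ is projectively equivalent to $W$. So $\mathcal W$ is a product, and $W$ is twisted K-polystable.
\end{proof}

\begin{rem}
The potentials of $(\zeta^{-\xi})_*\omega$ are uniformly bounded above, and converge to $\chi$ outside $B$. So these forms converge weakly to $\beta$ on $W_{reg}$. Thus the pair $(W,\beta)$ is the central fiber of a special degeneration of $(X,\omega)$, which is the statement left open in \cite[\S3.1]{DaSz}.
\end{rem}

\section{Proof of Theorem \ref{toric}}
\subsection{The limit pair}
Embed $X$ by the monomials, indexed by the lattice points of $m\triangle$. The torus $T=(\C^*)^n$ acts diagonally, and $X$ is the closure of the orbit of $\mathbf 1=[1:\dots:1]$. For a face $\cF'$, let $\Pi_{\cF'}$ be the projection onto the coordinates in $m\cF'$. We claim that
\begin{equation}\label{claim}
(X,[\Pi_\cF])\in\mathbf O .
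\end{equation}
Since $\mathbf O$ does not depend on the reference form, we can compute it using $\omega=\theta|_X$.

By uniqueness, $\omega_t$ is then $(S^1)^n$-invariant. The monomials are orthogonal, so $g_t$ can be taken diagonal. Let $(W,[A])$ be a limit given by Proposition \ref{limit}. Then $A$ is diagonal, $W$ is $T$-invariant, and the limit solution is $(S^1)^n$-invariant. The variety $W$ is irreducible and lies in no hyperplane. So it contains a point $d\mathbf 1$ with $d$ diagonal and invertible, and hence $W=dX$.

Translating by $d^{-1}$, we may assume $W=X$. Now $[A\mathbf 1]$ is a point of $X$, and so it lies in the $T$-orbit of some face $\cF'$. Translating by an element of $T$, we may assume $A=\Pi_{\cF'}$. The face $\cF'$ is proper, since $o\notin\mathbf O$.

In logarithmic coordinates $x$ on the open orbit, \ref{TKE} becomes
\[
\det(U_{ij})=e^{-w},\qquad w=RU+(1-R)\tilde U,\qquad \tilde U=\frac1m\log\sum_{y\in m\cF'\cap\mathbb Z^n}e^{\langle y,x\rangle}.
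\]
Here $U$ is smooth and strictly convex, and $DU$ maps $\mathbb R^n$ onto the interior of $\triangle$. The convex function $w$ has bounded gradient and $e^{-w}$ is integrable, so $\int Dw\,e^{-w}dx=0$. As in \cite{Li1}, this gives
\[
-\frac{R}{1-R}P_c=\frac1{Vol(\triangle)}\int_{\mathbb R^n}D\tilde U\,e^{-w}dx .
\]
The left side is $Q$. The right side is an average of points in the relative interior of $\cF'$, and so it lies in that relative interior. Hence $\cF'=\cF$, which proves \eqref{claim}.

The point \eqref{claim} is the limit of $o$ under a one parameter subgroup of $T$ given by the relative interior of the normal cone of $\cF$. So Theorem \ref{main} holds with $W=X$, $\Pi=\Pi_\cF$ and $Z=X_\cF$. The norm of each monomial in $m\cF$ is a weighted geometric mean of the $\|s_\alpha\|^m$ with $p_\alpha\in\cF$. Therefore, for every reference form,
\begin{equation}\label{chitoric}
\chi=\log\sum\nolimits'\|s_\alpha\|^2+O(1).
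\end{equation}
Thus $B=Bs(\mathfrak L_\cF)$, and the part of $\beta$ carried by $B$ is $\sum a_i[D_i]$. This gives \eqref{toricRic}.

Now let $\omega$ be arbitrary, and let $g_t$ be as in Theorem \ref{main}, so that $g_tX\to X$. The orbit of $X$ in the Hilbert scheme is locally closed, and the map from $G$ onto it is a submersion. So $g_tX=\epsilon_tX$, where $\epsilon_t\to1$ in $G$. Then $\sigma_t=g_t^{-1}\epsilon_t$ lies in $\Aut(X)$, and $\sigma_t^*\omega_t=\epsilon_t^*(g_t)_*\omega_t\to\omega_\infty$.

\subsection{Conic behavior of the limit metric}
Put $\gamma_i=(1-R)a_i$. The right side of \ref{TKE} has finite mass. By \eqref{chitoric}, it follows that $\gamma_i<1$ and that its density is in $L^{1+\epsilon}$. For $a_i>0$ and small $\epsilon'>0$, the form
\[
\theta_i=\theta+\epsilon' dd^c\|s_{D_i}\|^{2-2\gamma_i}
\]
is a conic metric with angle $2\pi(1-\gamma_i)$ along $D_i$. Its bisectional curvature is bounded above, by the appendix of Li and Rubinstein to \cite{JMR}. We may take $\omega_{cone}=\theta+\sum_{a_i>0}\theta_i$.

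Fix $i$ with $a_i>0$. Following \cite{DaSo}, we show that $\omega_\infty\ge C^{-1}\theta_i$. Write the equation as
\[
\omega_\infty^n=e^{-F}\|s_{D_i}\|^{-2\gamma_i}\Omega,\qquad F=R\psi_\infty+(1-R)\big(\chi-a_i\log\|s_{D_i}\|^2\big).
\]
By \eqref{chitoric}, $F$ is bounded above, so it is quasi-psh on $X$. Demailly's regularization gives smooth $F_j\downarrow F$ with $dd^cF_j\ge-C\theta$. Let $\eta_j\in c_1(X)$ be the solution with bounded potential of
\[
\eta_j^n=e^{c_j-F_j}\|s_{D_i}\|^{-2\gamma_i}\Omega ,
\]
where the normalizing constants $c_j$ tend to $0$. It is smooth outside $D_i$ and quasi-isometric to $\theta_i$ \cite{JMR,GP}. The densities converge in $L^{1+\epsilon}$. By Ko\l odziej's estimates \cite{Ko}, $\eta_j\to\omega_\infty$, and $\eta_j=\theta_i+dd^c\phi_j$ with $|\phi_j|\le C$.

Outside $D_i$ we have $Ric(\eta_j)\ge-C\theta_i$, uniformly in $j$. Put $\tau=tr_{\eta_j}\theta_i$. The Chern-Lu inequality gives $\Delta_{\eta_j}\log\tau\ge-C\tau$. So for a fixed large $\Lambda$ and all $0<\delta<1$,
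\[
\Delta_{\eta_j}\big(\log\tau+\delta\log\|s_{D_i}\|^2-\Lambda\phi_j\big)\ge\tau-n\Lambda .
\]
The function in brackets attains its maximum outside $D_i$, and $\tau\le n\Lambda$ there. Hence it is bounded above independently of $j$ and $\delta$. Letting $\delta\to0$ and then $j\to\infty$, we get $\omega_\infty\ge C^{-1}\theta_i$.

Summing over $i$ and using $\omega_\infty\ge C^{-1}\theta$ gives the lower bound in \eqref{conic}. By \eqref{chitoric}, $\omega_\infty^n\le C\varrho^{-(1-R)}\omega_{cone}^n$. Together with the lower bound, this gives the upper bound. Theorem \ref{toric} is proved. \qed

\section{Examples}
The polytope data below are computed in \cite{Li2}.

\begin{exmp}
Let $X=Bl_p\PP^2$, so that $R=\frac67$. Here $Z$ is the exceptional curve, and $\pi$ extends to the ruling $X\to Z$. The fixed divisor is $2D_\infty$, where $D_\infty$ is a line not passing through $p$, and $\varrho$ has no zeros. For every reference form the limit satisfies
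\[
Ric(\omega_\infty)=\tfrac67\,\omega_\infty+\tfrac17\,\pi^*(\omega|_Z)+\tfrac27\,[D_\infty],
\]
and it is a conic metric with angle $2\pi\times\frac57$ along $D_\infty$. If $\omega|_Z$ is a round metric, the limit is the $U(2)$-invariant one of \cite{ShZh}, whatever $\omega$ is away from $Z$. The equation also recovers $\omega|_Z$ from $\omega_\infty$. So the dependence on $\omega|_Z$ in Theorem \ref{main}(4) cannot be removed.
\end{exmp}

\begin{exmp}
Let $X=Bl_{p,q}\PP^2$, so that $R=\frac{21}{25}$. Here $Z$ is the strict transform of the line through $p$ and $q$. The fixed divisor is $D_1+D_2$, and $\varrho$ vanishes only at the point $D_1\cap D_2$. For every reference form, the limit has cone angle $2\pi\times\frac{21}{25}$ along $D_1$ and $D_2$ away from that point. Near the point, in coordinates with $D_i=\{z_i=0\}$,
\[
C^{-1}\omega_{cone}\le\omega_\infty\le C(|z_1|^2+|z_2|^2)^{-4/25}\,\omega_{cone}.
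\]
\end{exmp}

\end{document}
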